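# THE SEIBERG-WITTEN FLOER HOMOTOPY TYPE OF SEIFERT FIBERED SPACES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Seiberg-Witten Floer homotopy type of every Seifert fibered space to which the constructions of Manolescu and of Sasahira and Stoffregen apply, in any genus and equivariantly for groups of symmetries. For a rational homology sphere, it is the one-point compactification of a union of linear spaces of holomorphic data. In higher genus, it is glued from Thom spaces over the Jacobian. We give a formula for its integral Borel cohomology, which can have torsion of any order.

## 1. Introduction

Let $\pi\colon Y\to\Sigma$ be a Seifert fibration of a closed, connected, oriented three-manifold. For orientable $\Sigma$ and non-zero degree, Mrowka, Ozsváth and Yu [19] identified the irreducible monopoles on $Y$ with divisors on $\Sigma$, and the flow lines with divisors on a ruled surface. These spaces of flow lines need not be regular, and their description leaves open how they fit together. That information is recorded by the Floer homotopy type of [17], [22], which we compute here.

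Give $Y$ a metric
$$g_Y=\eta^2+\pi^*g_\Sigma,\qquad d\eta=2\xi*\eta,$$
where $i\eta$ is a connection form, $\xi$ is a constant, and $g_\Sigma$ is any orbifold metric. If $\Sigma$ is non-orientable, $\eta$ is defined only up to sign. We speak of the *contact case* when $\Sigma$ is orientable and $\xi\ne0$. Then $Y$ is the circle bundle of an orbifold line bundle $N$, and we orient $Y$ so that $\xi>0$, that is, $\deg N<0$. The other orientation is treated in Remark 5.2.2.

Fix a $\mathrm{Spin}_c$ structure with torsion first Chern class, with spinor bundle $W$, and a connection $B_0$ with flat determinant. For a real one-form $a$, let $D_a$ be the Dirac operator of [19] associated to $B_0+ia$. The spinors form a Hilbert bundle over the torus $J=H^1(Y;\mathbb R)/2\pi H^1(Y;\mathbb Z)$. One projects the Seiberg-Witten flow to a finite rank subbundle $F_n$ and a finite-dimensional space $C_n$ of coexact one-forms. The Floer homotopy type is a formal desuspension of the Conley index $\mathcal I_n$ of the projected flow, for large $n$.

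The construction is equivariant for a compact group $G$ of symmetries preserving $F_n$ (see Section 2.3). When $b_1(Y)=0$, we may take for $G$ the group of all symmetries. It contains the constant gauge transformations, the lifts of the Seifert circle action, and the linear and antilinear lifts of orientation- and fiber-preserving isometries.

Write $C_n^-$ for the negative space of $*d$ on $C_n$, and $\mathrm{Cone}(A\subset B)$ for the mapping cone of an inclusion. In the contact case, let $I=[-s_0,s_0]$ be the interval specified in Section 2.2. Otherwise let $I=\{0\}$.

**Theorem 1.** *For all large $n$ there is a $G$-equivariant homotopy equivalence*
$$\mathcal I_n\simeq S^{C_n^-}\wedge X,\qquad X=\mathrm{Cone}(\Omega\subset F_n\times I),$$
*where $\Omega=\{(h,\psi,s):\ h\in J,\ \psi\in (F_n)_h,\ s\in I,\ \langle D_{h+s\eta}\psi,\psi\rangle<0\}$.*

There is no hypothesis on the genus, the orientability of $\Sigma$, the degree, or the non-degeneracy of the reducibles. The irreducible monopoles and the flow lines are all accounted for by a family of linear operators.

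In the contact case $X$ has a holomorphic description. Write $W=E\oplus(E\otimes\pi^*K_\Sigma^{-1})$. Let $E_1,\dots,E_r$ be the orbifold line bundles over $\Sigma$ which pull back to $E$ and satisfy
$$0\le\deg E_i\le\deg K_\Sigma,$$
listed by decreasing degree. Each $h\in J$ gives $E_i$ a holomorphic structure.

**Theorem 2.** *In the contact case there are complex vector bundles $V_0,\dots,V_r$ over $J$ and maps $\partial_i\colon V_i\to V_{i-1}$, quasi-isomorphic to the families of Dolbeault complexes of the $E_i$, such that $X$ is the homotopy colimit of*
$$\mathrm{Th}(V_0)\xleftarrow{\partial_1}X_1\xrightarrow{\mathrm{id}}\mathrm{Th}(V_1)\xleftarrow{\partial_2}\cdots\xleftarrow{\partial_r}X_r\xrightarrow{\mathrm{id}}\mathrm{Th}(V_r).$$
*Here $\mathrm{Th}(V)=\mathrm{Cone}(V-0\subset V)$ and $X_i=\mathrm{Cone}(V_i-\ker\partial_i\subset V_i)$. The equivalence is equivariant for the subgroup of $G$, of index at most two, which acts trivially on $I$.*

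When $\Sigma$ has genus zero, $J$ is a point. Put
$$U=\bigoplus_{i=1}^r\big(H^0(E_i)\oplus H^1(E_i)\big),\qquad U_j=\bigoplus_{i\le j}H^0(E_i)\oplus\bigoplus_{i>j}H^1(E_i).$$

**Theorem 3.** *Let $Y$ be a Seifert fibered rational homology sphere with orientable base, and let $G$ be its full group of symmetries. Its Floer homotopy type for the metric $g_Y$ is $G$-equivalent to $\Sigma^{-U_\flat}Z^+$, where $Z^+$ is the one-point compactification of*
$$Z=U_0\cup U_1\cup\dots\cup U_r\subset U$$
*and $U_\flat$ is the representation in Equation 13. If $g_\Sigma$ is scaled to have large area, then*
$$U_\flat=\bigoplus_{2\deg E_i\ge\deg K_\Sigma}H^0(E_i)\ \oplus\bigoplus_{2\deg E_i\le\deg K_\Sigma}H^1(E_i).$$

Since the equivalence is equivariant, it passes to fixed points. The real Floer homotopy type of [14] arises from the fixed points of an antilinear involution.

**Corollary 1.0.1.** *Let $Y$ be as in Theorem 3, and let $\iota\in G$ be an antilinear involution. If $\iota$ preserves the orientation of the fibers, the real Floer homotopy type is a sphere. Otherwise it is a desuspension of $(\bigcup_jU_j^\iota)^+$, where $U_j^\iota$ is a real form of $U_j$.*

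For arbitrary genus $g$, let $\Lambda=H^*(J;\mathbb Z)[u]$ with $\deg u=2$, and let $\theta\in H^2(J;\mathbb Z)$ be the theta class. Let $d_i$ be the degree of the de-singularization of $E_i$, and set
$$\ell_j=\sum_{i\le j}(d_i+1-g),\qquad \Lambda_j=u^{\ell_j}e^{-j\theta/u}\Lambda\ \subset\ \Lambda[u^{-1}].$$
Define
$$\delta\colon\bigoplus_{j=0}^r\Lambda_j\to\bigoplus_{i=1}^r(\Lambda_{i-1}+\Lambda_i),\qquad \delta(x)_i=x_i-x_{i-1}.$$

**Theorem 4.** *In the contact case there is, up to an overall shift of degrees, an exact sequence of graded $\Lambda$-modules*
$$0\to(\operatorname{coker}\delta)^{*-1}\to\widetilde H^*_{S^1}(\mathcal I_n;\mathbb Z)\to(\Lambda_0\cap\dots\cap\Lambda_r)^*\to0 .$$

**Corollary 1.0.2.** *For every $m\ge2$ there is a Seifert fibered space with $b_1=2$, and a $\mathrm{Spin}_c$ structure on it, whose Floer spectrum has an element of order $m$ in its integral Borel cohomology.*

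The closest earlier result is due to Dai, Sasahira and Stoffregen [5]. They identified the $S^1$- and $\mathrm{Pin}(2)$-equivariant Floer spectra of almost-rational plumbings with spectra built from Némethi's graded roots [20], and gave a sheaf-theoretic interpretation in certain cases. Their class includes the manifolds of Theorem 3. Kang, Park and Taniguchi [11], [12] constructed comparison maps which are equivariant for $O(2)$ or $S^1\times\mathbb Z/p$, and are equivalences after restriction to $S^1$. Theorem 3 gives an equivalence for the whole symmetry group.

Baraglia and Hekmati [4] showed that the $S^1$-equivariant type is a sphere when the base is $\mathbb{RP}^2$. Fukumoto and Taniguchi [7] found the local equivalence class of the real type for odd involutions commuting with the circle action; see also [14] for the first case of Corollary 1.0.1. For $b_1>0$, the earlier computations known to us are the examples in [13], [22], such as circle bundles of large degree. For $b_1>0$, our results concern the unparameterized spectrum of [22]. Its homology is conjectured there to be monopole Floer homology, and we do not prove that conjecture.

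The proof uses neither cobordism maps nor exact triangles. We switch off the coupling between the spinor and all but finitely many modes of the connection, and show that compactness persists. The main input is a form of the vanishing argument of [23] and [19, Proposition 6.0.10] which survives this non-local deformation. The passage from a family of quadratic forms to its negative eigenspaces is in the spirit of Agrachev [1], and of the treatment of reducibles by Kronheimer and Mrowka [15].

Section 2 sets up the equations, and Section 3 contains the estimates for finite-dimensional approximation. Section 4 constructs the deformation, and Section 5 deduces Theorem 1. Section 6 proves Theorems 2 and 3, Section 7 proves Theorem 4, and Section 8 gives examples.

## 2. The Seiberg-Witten Flow

### 2.1. The Dirac operator

When $\Sigma$ is non-orientable, formulas involving $\eta$ are read on the double cover $\widetilde Y$ which orients the fibers. Let $e_1$ be dual to $\eta$, and complete it to an oriented orthonormal frame by horizontal lifts $e_2,e_3$ of a local frame on $\Sigma$. Then $[e_1,e_2]=[e_1,e_3]=0$. We write spinors as $\psi=(\alpha,\beta)$, with
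$$\rho(e_1)=\begin{pmatrix}i&0\\0&-i\end{pmatrix},\quad\rho(e_2)=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad\rho(e_3)=\begin{pmatrix}0&i\\i&0\end{pmatrix}.$$

Following [19], connections on $W$ are spinorial for the connection $d\oplus\pi^*\nabla_\Sigma$ on $TY$. Thus $B_0$ preserves the splitting of $W$, and has curvature $\frac12\pi^*F_{K_\Sigma}$ on $E$. With $\nabla=B_0+ia$,
$$D_a=\begin{pmatrix}T_a&P_a^*\\P_a&-T_a\end{pmatrix},\qquad T_a=i\nabla_1,\quad P_a=\nabla_2+i\nabla_3 .$$
The Levi-Civita Dirac operator is $\widehat D_a=D_a-\xi/2$ [19, Lemma 5.2.1].

The Chern-Simons-Dirac functional is
$$\mathcal L(a,\psi)=\tfrac12\int_Ya\wedge da+\tfrac12\langle D_a\psi,\psi\rangle .$$
Its gradient is $(*da+q(\psi),D_a\psi)$, where $\langle q(\psi),a\rangle=\frac12\langle i\rho(a)\psi,\psi\rangle$. Explicitly,
$$q=-\tfrac12(|\alpha|^2-|\beta|^2)\eta+q^\perp,\qquad q^\perp=\operatorname{Re}(i\Theta),\quad\Theta=\alpha\bar\beta\,(e^2+ie^3).\tag{1}$$
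Here $\perp$ denotes the horizontal part of a one-form. The form $\Theta$ is a section of $\pi^*K_\Sigma$, and the connection induced on this bundle does not depend on $a$.

### 2.2. A finite-dimensional space of connections

Let $\mathcal H$ and $\mathcal C$ be the spaces of harmonic and coexact one-forms. If $\Sigma$ is orientable, $\mathcal H$ is spanned by the pull-backs of harmonic forms on $\Sigma$, together with $\eta$ when $\xi=0$. Put $\mathcal K=\mathcal H\oplus\mathbb R\eta$ in the contact case, and $\mathcal K=\mathcal H$ otherwise. Let $\Pi$ be the $L^2$ projection to $\mathcal K$. It commutes with $*d$, with taking horizontal parts, and with pull-back to $\widetilde Y$.

For $a\in\mathcal K$, the curvature of $B_0+ia$ pulls back from $\Sigma$. So $T_a$ commutes with $P_a$, and
$$D_a^2=T_a^2+\operatorname{diag}(P_a^*P_a,\ P_aP_a^*).\tag{2}$$

**Lemma 2.2.1.** *Suppose that $a\in\mathcal K$ and $D_a\psi=0$. If $\Pi q^\perp(\psi)=0$, then $\alpha=0$ or $\beta=0$. If $\Pi q(\psi)=0$, then $\psi=0$.*

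**Proof.** By Equation 2, $\alpha$ and $\bar\beta$ are parallel along the fibers and holomorphic in the horizontal directions. So $\Theta$ is the pull-back of a holomorphic one-form, and $q^\perp=\Pi q^\perp$. If this vanishes, then $\alpha=0$ or $\beta=0$ by unique continuation. The vanishing of the $\eta$-component of $\Pi q$ says that $\|\alpha\|=\|\beta\|$. □

Consider the contact case. For $h\in\mathcal H$, the operator $T=T_h$ is independent of $h$, and
$$D_{h+s\eta}=D_h-s\gamma,\qquad\gamma=\operatorname{diag}(1,-1).$$
By Equation 2, $\gamma$ commutes with $D_h^2$.

The spectrum of $T$ is a coset of $\mathbb Z$. For $\lambda$ in this coset, the connection $B_0+i(h+\lambda\eta)$ on $E$ descends to an orbifold line bundle $E(\lambda)$ over $\Sigma$ [19, Proposition 5.1.3]. By Chern-Weil theory,
$$\deg E(\lambda)=\tfrac12\deg K_\Sigma-\lambda|\deg N| .$$
On the $\lambda$-eigenspace of $T$, the operator $P_h$ is the Dolbeault operator $\sqrt2\,\bar\partial$ of $E(\lambda)$. Hence $D_{h+s\eta}$ is invertible unless $s$ is an eigenvalue $\lambda$ of $T$, and then its kernel is $H^0(E(\lambda))\oplus H^1(E(\lambda))$.

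Put $\lambda_*=\deg K_\Sigma/(2|\deg N|)$. The *walls* are the eigenvalues $\lambda_1<\dots<\lambda_r$ of $T$ with $|\lambda_i|\le\lambda_*$, and $E_i=E(\lambda_i)$. Choose
$$s_0>s_1>\max(\lambda_*,0)$$
so close to this maximum that, for $|s|\le s_0$, the operator $D_{h+s\eta}$ is invertible unless $s$ is a wall. This is possible even when $\lambda_*<0$ and $0$ is an eigenvalue, since $E(0)$ then has no cohomology.

### 2.3. The Floer homotopy type

Let $\Gamma$ be the group of harmonic maps $Y\to S^1$ which equal $1$ at a chosen point of a regular fiber. Then $J=\mathcal H/\Gamma$, and the spinors form a flat Hilbert bundle
$$\mathcal E=(\mathcal H\times L^2(W))/\Gamma\to J .$$
We use the Sobolev norms $\|\psi\|_j=\|(1+D_h^2)^{j/2}\psi\|$, and the analogous norms on $\mathcal C$. We write $\mathcal E^A$ for the spectral subspace of $D_h$ belonging to an interval $A$.

A *symmetry* is a linear or antilinear isometry of $W$ which preserves $\rho$ and $B_0$, and covers an orientation-preserving isometry of $Y$ taking fibers to fibers. Let $G$ be a compact group of symmetries containing the constant gauge transformations and normalizing $\Gamma$. It acts on all the spaces above, and acts on $I$ through $\pm1$.

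Write $a=h+b$ with $h\in\mathcal H$ and $b\in\mathcal C$. The Seiberg-Witten flow in Coulomb gauge is
$$\dot a+*da-d\varphi+q(\psi)=0,\qquad\dot\psi+i\varphi\psi+\widehat D_a\psi=0,\qquad\varphi=\Delta^{-1}d^*q(\psi),\tag{3}$$
where $\varphi$ has mean zero. It descends to $\mathcal E\times\mathcal C$. Fix $k\ge3$. The *norm* of $x=(h,\psi,b)$ is the $L^2_k$ norm of $(\psi,b)$. A *bounded trajectory* is a solution defined on all of $\mathbb R$ whose norm is bounded.

**Definition 2.3.1.** An *approximating sequence* consists of smooth $G$-invariant subbundles $F_n\subset\mathcal E$ which have, in each fiber, the form
$$F_n=F_n'\oplus\mathcal E^{[\mu_n^-,\mu_n^+]}\oplus F_n'',\qquad F_n'\subset\mathcal E^{[\mu_n^--\delta_0,\,\mu_n^-)},\quad F_n''\subset\mathcal E^{(\mu_n^+,\,\mu_n^++\delta_0]} .$$
Here $\mu_n^\pm\to\pm\infty$ and $\delta_0$ is fixed. We call the two intervals of length $\delta_0$ the *bands*. The spaces $C_n\subset\mathcal C$ are the spectral subspaces of $*d$ for bounded intervals exhausting $\mathbb R$.

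Projecting Equation 3 orthogonally gives a flow on $F_n\times C_n$. We will see that a large ball is an isolating neighborhood for large $n$. Its equivariant Conley index [6] is $\mathcal I_n$.

For $b_1=0$, spectral subspaces form an approximating sequence for every $G$. The Floer homotopy type for $g_Y$ is the desuspension of $\mathcal I_n$ by $C_n^-$ and by the non-positive space of $\widehat D_0$ on $F_n$ [17], [3]. A further shift by a rational multiple of $\mathbb C$ gives Manolescu's metric-independent invariant.

For $b_1>0$, Sasahira and Stoffregen [22, Chapter 2] obtain approximating sequences by intersecting spectral sections. For $G=S^1$ this requires the triple cup product to vanish. Among Seifert fibrations, that excludes only those of degree zero over an orientable base of positive genus.

## 3. Finite-Dimensional Approximation

The lemmas of this section are variants of those in [17], [22], in a form which applies to our deformation.

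### 3.1. A linear estimate

Let $\chi$ be a smooth function with compactly supported derivative. Fourier inversion and Duhamel's formula for the derivative of $e^{itD_h}$ give, for $v\in\mathcal H$,
$$\|\nabla_v\,\chi(D_h)\|_{L^2_j\to L^2_j}\le C_j\,|v|\,\|\widehat{\chi'}\|_{L^1}.\tag{4}$$
If $\chi$ is constant on each band, then $\chi(D_h)$ preserves $F_n$. Since the bands have bounded length, the projections $p_n$ to $F_n$ are uniformly bounded on each $L^2_j$.

**Lemma 3.1.1.** *Let $F$ be $\mathcal E$ or $F_n$, with projection $p$. Let $j\ge0$ and $0<\vartheta<1$. Suppose that a path $(h,\psi)\colon\mathbb R\to F$ satisfies*
$$|\dot h|\le M_0,\qquad\|\psi\|_j+\|p(\nabla_t\psi+D_h\psi)\|_j\le M .$$
*Then $\|\psi\|_{j+\vartheta}\le CM$, where $C=C(j,\vartheta,M_0)$ is independent of $n$. The same holds for paths in $\mathcal C$, with $*d$ in place of $D_h$.*

**Proof.** Let $\chi$ increase from $0$ to $1$ on $[0,1]$, and put $\chi_m(x)=\chi(x-m)$. Take $m\ge1$ such that $[m,m+1]$ misses the bands, and let $y=\|\chi_m(D_h)\psi\|$. The spinor $\chi_m(D_h)^2\psi$ lies in $F\cap\mathcal E^{[m,\infty)}$. Pairing it with $\nabla_t\psi+D_h\psi$ and using Equation 4, we get
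$$\tfrac12(y^2)^{\textstyle\cdot}\le-my^2+Cm^{-j}My .$$
As $y$ is bounded on $\mathbb R$, it follows that $y\le Cm^{-j-1}M$.

The excluded values of $m$ fill an interval of bounded length. So, for every $m\ge1$, the component of $\psi$ in $\mathcal E^{[m,\infty)}$ has $L^2$ norm at most $Cm^{-j-1}M$. Reversing time gives the same bound on $\mathcal E^{(-\infty,-m]}$. Now sum over dyadic intervals. The proof for $\mathcal C$ is the same. □

### 3.2. Continuation

Consider a compact family of equations of the form
$$\dot h=-\mathcal N_0(x),\qquad\dot b+*db=-\mathcal N_1(x),\qquad\nabla_t\psi+D_h\psi=-\mathcal N_2(x),$$
where $\mathcal N$ is smooth from $L^2_k$ to $L^2_k$ and bounded on bounded sets. In the $n$th projected equation we allow an additional *negligible* term. This means a term which, on each ball, is bounded in $L^2_k$ independently of $n$ and tends to zero uniformly in $L^2$.

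**Lemma 3.2.1.** *Suppose that all bounded trajectories of the family have norm less than $R$ at all times. Let $R'\ge R$. For large $n$, every trajectory of the projected equations which stays in the closed ball of radius $R'$ has norm less than $R$ at all times.*

**Proof.** Otherwise there are such trajectories $x_n$, with $n\to\infty$, for which $x_n(0)$ has norm at least $R$. By Lemma 3.1.1 they are bounded in $L^2_{k+1/2}$.

If $\chi$ has compact support, then $\chi(D_h)p_n=\chi(D_h)$ for large $n$. So $h_n$, $\chi(D_{h_n})\psi_n$ and $\chi(*d)b_n$ have uniformly bounded time derivatives. By the Arzelà-Ascoli theorem, a subsequence of the $x_n$ converges in $L^2_k$, locally uniformly in time. The limit satisfies an equation of the family after applying any such cut-off, so it is a bounded trajectory. Its norm at time $0$ is at least $R$, a contradiction. □

In this situation the ball of radius $R$ isolates for the whole family. If the family is connected and equivariant, the equivariant Conley index is therefore constant along it.

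**Remark 3.2.2.** The lemma also reconciles the different conventions for $\mathcal I_n$. Changing the normalization of $\varphi$ alters trajectories only by time-dependent phases. A Sobolev-orthogonal projection to $F_n$ is orthogonal for $\langle w_n(D_h)\cdot,\cdot\rangle$, where $w_n-1$ is supported near the bands and tends to zero with all its derivatives. Both lemmas hold for such projections, along the linear path from $w_n$ to $1$, on replacing $\chi_m$ by $\chi_m\sqrt{w_n}$.

## 4. Deforming the Flow

### 4.1. The deformation

Put $M_\tau=\Pi+\tau(1-\Pi)$, and consider the equations
$$\dot a+*da-d\varphi+M_\tau q(\psi)=0,\qquad\dot\psi+i\varphi\psi+(D_{M_{\tau'}a}-c)\psi=0,\qquad\varphi=\tau\Delta^{-1}d^*q(\psi).\tag{5}$$
They are invariant under $\Gamma$ and $G$. For $\tau=\tau'=1$ and $c=\xi/2$ they are Equation 3. The first three stages of the deformation are as follows.

1. Move $c$ from $\xi/2$ to $0$.
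2. Move $\tau$ from $1$ to $0$.
3. Move $\tau'$ from $1$ to $0$.

The result is the product of the linear flow $\dot b=-*db$ on $\mathcal C\cap\mathcal K^\perp$ with the downward gradient flow of $\mathcal L$ restricted to connections in $\mathcal K$.

In the contact case there is a fourth stage. Let $\sigma_0\colon\mathbb R\to(-s_0,s_0)$ be an odd diffeomorphism with $0<\sigma_0'\le1$, equal to the identity on $[-s_1,s_1]$. We replace the restriction of $\mathcal L$ by
$$\mathcal L_\sigma(h,s,\psi)=\xi\operatorname{Vol}(Y)s^2+\tfrac12\langle D_{h+\sigma(s)\eta}\psi,\psi\rangle,$$
and move $\sigma$ linearly from the identity to $\sigma_0$.

**Theorem 4.1.1.** *There is an $R$ such that every bounded trajectory, at every stage of the deformation, has norm less than $R$ at all times.*

The proof occupies the rest of this section. By repeated use of Lemma 3.1.1, each bounded trajectory is smooth, with all derivatives bounded modulo $\Gamma$. Its time translates are therefore precompact in $C^\infty_{loc}$. When applying the maximum principle, we may pass to a limit of translates and assume that the supremum is attained. We may also assume that $\Sigma$ is orientable, since the equations pull back to $\widetilde Y$.

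### 4.2. The vanishing argument

In Stages 2 and 4 the spinor equation reads
$$(\nabla_t+i\nabla_1)\alpha+P^*\beta=0,\qquad(\nabla_t-i\nabla_1)\beta+P\alpha=0.\tag{6}$$
In this subsection and the next, covariant derivatives on $\mathbb R\times Y$ refer to $B_0+ia'+i\varphi\,dt$. Here $a'=a$ in Stage 2, and $a'=h+\sigma(s)\eta$ in Stage 4. Put $\omega=\dot a'-d\varphi+*da'$. In both stages
$$\omega^\perp=-M_\tau q^\perp,\tag{7}$$
with $\tau=0$ in Stage 4.

**Proposition 4.2.1.** *On a bounded trajectory in Stage 2 or 4, we have $P\alpha=0$ and $P^*\beta=0$. Moreover, $\alpha\equiv0$ or $\beta\equiv0$.*

**Proof.** The vector fields $\partial_t+ie_1$ and $e_2+ie_3$ commute. Evaluating the curvature on them gives
$$[\nabla_t+i\nabla_1,P]\alpha=i(\omega_2+i\omega_3)\alpha=i\rho(\omega^\perp)\alpha .$$
Let $z(t)=\operatorname{Re}\langle P\alpha,\beta\rangle_{L^2(Y)}$. Since $i\nabla_1$ is symmetric, Equations 6 and 7 give
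$$\begin{aligned}\dot z&=\operatorname{Re}\langle(\nabla_t+i\nabla_1)P\alpha,\beta\rangle+\operatorname{Re}\langle P\alpha,(\nabla_t-i\nabla_1)\beta\rangle\\&=-\langle M_\tau q^\perp,q^\perp\rangle-\|P^*\beta\|^2-\|P\alpha\|^2 .\end{aligned}$$
The operator $M_\tau$ is non-negative, so $z$ is non-increasing. As $z$ is bounded, $\|P\alpha\|^2$ is integrable over $\mathbb R$. Hence $z$ tends to zero along sequences going to $+\infty$ and to $-\infty$, and so $z\equiv0$. Thus
$$P\alpha=0,\qquad P^*\beta=0,\qquad M_\tau q^\perp=0 .$$
In particular $\omega^\perp=0$ and $\Pi q^\perp=0$.

The two commuting vector fields define a complex structure on $\mathbb R\times Y$. Since $\omega^\perp=0$, the curvature has no $(0,2)$ part. So $\alpha$ and $\bar\beta$ are holomorphic sections of holomorphic line bundles, and $\Theta$ is a bounded holomorphic section of $\pi^*K_\Sigma$.

By Liouville's theorem, $\Theta$ is constant on each cylinder $\mathbb R\times(\text{regular fiber})$. It is therefore the pull-back of a holomorphic one-form on $\Sigma$. By Equation 1, $q^\perp=\Pi q^\perp=0$. Hence $\alpha\bar\beta\equiv0$, and one of the factors vanishes identically. □

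### 4.3. Pointwise bounds

**Lemma 4.3.1.** *There is a uniform bound for $|\psi|$ on the bounded trajectories of Stages 1 and 2.*

**Proof.** In Stage 1, the spinor solves the Levi-Civita Dirac equation on the cylinder, up to a bounded scalar term. The Weitzenböck formula gives
$$\tfrac12\Delta|\psi|^2\le-|\nabla\psi|^2+C|\psi||\nabla\psi|+C|\psi|^2-\tfrac12|\psi|^4,$$
where $\Delta$ is the non-negative Laplacian on the cylinder. The maximum principle bounds $|\psi|$.

In Stage 2 we may assume that $\beta\equiv0$, since reversing the orientations of both fiber and base interchanges $\alpha$ and $\beta$. Apply $-\nabla_t+i\nabla_1$ to $(\nabla_t+i\nabla_1)\alpha=0$, apply $P^*$ to $P\alpha=0$, and add. Using $\eta([e_2,e_3])=-2\xi$, we obtain
$$\nabla^*\nabla\alpha+2i\xi\nabla_1\alpha+(\omega_1+\tfrac12k_\Sigma)\alpha=0,$$
where $k_\Sigma$ is the Gauss curvature.

Let $w=|\alpha|^2$, and let $\bar w(t)$ be its average over $Y$. Equations 1 and 5 give $2\omega_1=\tau w+(1-\tau)\bar w$. Hence
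$$\Delta w\le\big(C_0-\tau w-(1-\tau)\bar w\big)w,\qquad C_0=2\xi^2+\sup|k_\Sigma|.\tag{8}$$
The average of $w^2$ is at least $\bar w^2$. Averaging Inequality 8 therefore gives
$$\ddot{\bar w}\ge\bar w(\bar w-C_0),$$
in which $\tau$ no longer appears. Since $\bar w$ is bounded, $\bar w\le C_0$.

Finally, $\Delta w\le C_0w$. The mean value inequality [8, Theorem 9.20] bounds $w$ on $\{t\}\times Y$ by a fixed multiple of its integral over $[t-1,t+1]\times Y$. □

### 4.4. Proof of Theorem 4.1.1

Consider Stages 1 and 2. By Lemma 4.3.1, $|\dot h|$, $\|\varphi\|_1$ and $\|\dot b+*db\|_0$ are uniformly bounded. As $*d$ is invertible on $\mathcal C$ and $b$ is bounded in time, $\|b\|_0$ is uniformly bounded too. Lemma 3.1.1 then bounds $b$ and $\psi$ in $L^2_{7/8}$.

The space $L^\infty\cap L^2_j$ is an algebra for each $j\ge0$. So $q(\psi)$ is bounded in $L^2_{7/8}$, and $b$ and $\varphi$ are bounded in $L^2_{7/4}\subset L^\infty$. From here on, each application of Lemma 3.1.1 gains another $7/8$ of a derivative, and we reach a uniform bound in $L^2_k$.

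In Stages 3 and 4, the form $(1-\Pi)a$ is a bounded solution of $\dot b+*db=0$ in $\mathcal C$, so it vanishes. Stage 3 therefore has the same bounded trajectories as the end of Stage 2.

In Stage 4 we may again assume that $\beta\equiv0$. A bundle of negative degree has no holomorphic sections, so $P\alpha=0$ implies $\langle T\alpha,\alpha\rangle\le\lambda_*\|\alpha\|^2$. With $y=\|\alpha\|^2/(2\operatorname{Vol}(Y))$, we have
$$\dot s=-2\xi s+\sigma'(s)y,\qquad\dot y\ge2(\sigma(s)-\lambda_*)y .$$
The first equation and boundedness give $s\ge0$. At a maximum of $s$ greater than $\max(\lambda_*,0)$, we would have $y>0$ and $\ddot s=\sigma'(s)\dot y>0$, which is impossible. So $s$ stays in the range where $\sigma$ is the identity, and the trajectory is one from Stage 3. □

## 5. The Conley Index

By Theorem 4.1.1 and Lemma 3.2.1, we may compute $\mathcal I_n$ at the end of the deformation. The linear factor contributes $S^{C_n^-}$, because in the contact case $\eta$ is a positive eigenvector of $*d$. It remains to treat the projected gradient flow of $\mathcal L_{\sigma_0}$ on $F_n\times\mathbb R$. We write the argument in the contact case. In the other cases one omits $s$ and all terms involving it.

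### 5.1. A gradient flow on $F_n\times\mathbb R$

We first modify the Dirac operator so that it preserves $F_n$. Let $\kappa$ be a smooth, compactly supported function with $\kappa(x)=x$ for $|x|\le\delta_0$, and put
$$\kappa_n(x)=\kappa(x-\mu_n^-)+\kappa(x-\mu_n^+).$$
For large $n$, the function $x-\kappa_n(x)$ is constant on each band. Let $\nu_n$ be dilates of a fixed even bump function with values in $[0,1]$. We choose them to be supported in $(\mu_n^-,\mu_n^+)$, and equal to $1$ on intervals exhausting $\mathbb R$. Set
$$\mathcal D_n(h,s)=D_h-\kappa_n(D_h)-s\,\nu_n(D_h)\gamma .$$
Since $\gamma$ commutes with $D_h^2$, this operator is self-adjoint and preserves $F_n$. Define
$$f_n(h,\psi,s)=\xi\operatorname{Vol}(Y)s^2+\tfrac12\langle\mathcal D_n(h,\sigma_0(s))\psi,\psi\rangle .$$

Give $F_n\times\mathbb R$ the complete metric determined by the $L^2$ norms and the connection $p_n\nabla$. The vertical gradient of $f_n$ is $\mathcal D_n\psi$. Because $\mathcal D_n\psi\in F_n$, the horizontal derivative along $v\in\mathcal H$ is $\frac12\langle(\nabla_v\mathcal D_n)\psi,\psi\rangle$.

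By Equation 4, the operators $\kappa_n(D_h)$ and $1-\nu_n(D_h)$, and their derivatives in $h$, are uniformly bounded on each $L^2_j$. For fixed $L$, their compressions to $\mathcal E^{[-L,L]}$ vanish when $n$ is large. For the derivatives, this follows by differentiating identities such as $\kappa_n(D_h)\chi(D_h)=0$. Consequently the quadratic forms of all these operators tend to zero, uniformly on bounded sets of $L^2_1$. In particular, $\operatorname{grad}f_n$ differs from the projected gradient of $\mathcal L_{\sigma_0}$ by a negligible term. By Lemma 3.2.1, we may use the downward gradient flow of $f_n$ to compute the index.

**Proposition 5.1.1.** *There are $\varepsilon,R_0>0$ such that, for all large $n$, we have $|\operatorname{grad}f_n|\ge\varepsilon$ wherever $\|\psi\|_0+|s|\ge R_0$. Moreover, for large $n$, all bounded trajectories of $f_n$ have norm less than $R$.*

**Proof.** Suppose the first claim fails. Then there are points with $n\to\infty$, $\|\psi_n\|_0+|s_n|\to\infty$ and $\operatorname{grad}f_n\to0$. The $s$-component of the gradient shows that $\|\psi_n\|_0\to\infty$.

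The unit spinors $\phi_n=\psi_n/\|\psi_n\|_0$ satisfy $\mathcal D_n\phi_n\to0$, so they are bounded in $L^2_1$. After passing to a subsequence, $h_n\to h$, $\sigma_0(s_n)\to s\in I$, and $\phi_n$ converges in $L^2$ to a unit spinor $\phi\in\ker D_{h+s\eta}$. Then $s$ is a wall, so $s_n\to s$ and $\sigma_0'(s_n)=1$ for large $n$. Dividing the $(h,s)$-components of the gradient by $\|\psi_n\|_0^2$ and passing to the limit gives $\Pi q(\phi)=0$. This contradicts Lemma 2.2.1.

At a critical point $\mathcal D_n\psi=0$, so $f_n=\xi\operatorname{Vol}(Y)s^2$. The critical values are therefore uniformly bounded, and so are the energies of bounded trajectories. By the first claim, such trajectories have uniformly bounded length in the region $\|\psi\|_0+|s|\ge R_0$. This bounds $\|\psi\|_0$, $|s|$ and $|\dot h|$ uniformly.

Iterating Lemma 3.1.1 on the equation $p_n(\nabla_t\psi+\mathcal D_n\psi)=0$ now gives a uniform bound $R'$ in $L^2_k$. Lemma 3.2.1 improves this bound to $R$. □

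### 5.2. Sublevel sets

The following lemma is standard. The index pair is of the type introduced by Gromoll and Meyer [9].

**Lemma 5.2.1.** *Let $f$ be a smooth invariant function on a complete Riemannian $G$-manifold $M$, with $|\operatorname{grad}f|\ge\varepsilon$ outside a compact set $K_0$. Suppose that the critical values lie in $(-C,C)$. Then the set of bounded downward trajectories has Conley index $\mathrm{Cone}(\{f\le-C\}\subset M)$.*

**Proof.** A trajectory segment in $f^{-1}[-C,C]$ has length at most $2C/\varepsilon$ outside $K_0$. So there is a compact invariant codimension-zero submanifold $K_1\subset f^{-1}(C)$ such that all trajectories starting outside its interior cross to $f^{-1}(-C)$.

Delete from $f^{-1}[-C,C]$ the trajectories through $f^{-1}(C)-K_1$. The remainder $A$ is closed, and lies within distance $2C/\varepsilon$ of $K_0\cup K_1$. So it is compact, and $(A,A\cap f^{-1}(-C))$ is an index pair. The closure of the deleted set is a product with $[-C,C]$. Hence $M$ deformation retracts equivariantly to $\{f\le C\}$, and then to $A\cup\{f\le-C\}$. □

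**Proof of Theorem 1.** Apply Lemma 5.2.1 to $f_n$. By Proposition 5.1.1, this computes the index of the ball of radius $R$. Rescaling $\psi$ shows that $\{f_n\le-C\}$ is a deformation retract of $\{\langle\mathcal D_n\psi,\psi\rangle<0\}$. The map $\sigma_0$ identifies $\mathbb R$ with the interior of $I$, and adding the boundary does not change the homotopy types. It remains to compare the two families of operators on $F_n$ given by
$$A^0=p_nD_{h+s\eta},\qquad A^1=\mathcal D_n(h,s),\qquad s\in I .$$

Fix $L>s_0+\sup|\kappa|+1$. For large $n$, each fiber splits as
$$F_n=\mathcal E^{[-L,L]}\oplus(F_n\cap\mathcal E^{(L,\infty)})\oplus(F_n\cap\mathcal E^{(-\infty,-L)}).\tag{9}$$
Both operators preserve the first summand, and agree there with $D_{h+s\eta}$. The quadratic form of $A^t=(1-t)A^0+tA^1$ is at least $\|\psi\|^2$ on the second summand, and at most $-\|\psi\|^2$ on the third. So on the sum of these two summands, the eigenvalues of $A^t$ have absolute value at least $1$.

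We can thus define $\Xi_t=(A^t)^{-1}(A^1-A^0)$, taking it to be zero on the first summand. It is unchanged by small changes of $L$. Locally on $J$ we may choose $\pm L$ outside the spectrum, so $\Xi_t$ is continuous in $(h,s)$. Solve
$$\dot\Phi_t=-\tfrac12\Xi_t\Phi_t,\qquad\Phi_0=1 .$$
Then $\Phi_t^*A^t\Phi_t$ is constant. So $\Phi_1$ is an equivariant bundle automorphism carrying $\Omega$ to $\{\langle\mathcal D_n\psi,\psi\rangle<0\}$. □

**Remark 5.2.2.** The flow on $-Y$ is the time reversal of the flow on $Y$. In the contact case, Theorem 1 holds for $-Y$ after replacing $C_n^-$ by the positive space of $*d$ on $C_n\cap\eta^\perp$, and $\Omega$ by
$$\{\langle D_{h+s\eta}\psi,\psi\rangle>0\}\cup\{|s|>s_1\}.$$
To see this, apply Lemma 5.2.1 to $-f_n$ with $C=\xi\operatorname{Vol}(Y)s_1^2$. The inclusion of $\{f_n>C\}$ in $\{\langle\mathcal D_n\psi,\psi\rangle>0\}\cup\{|s|>s_1\}$ is an equivalence over each of these two open sets and over their intersection, by rescaling $\psi$.

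## 6. Crossing the Walls

For the rest of the proofs we are in the contact case, and $n$ is large. Write $F=F_n$ and $A_s=p_nD_{h+s\eta}$. Let $Q_s$ be the quadratic form of $A_s$, and let $\Omega_s=\{Q_s<0\}\subset F$. By the discussion of Equation 9, $A_s$ has the same kernel as $D_{h+s\eta}$.

The walls divide $I$ into closed intervals $I_0,\dots,I_r$. Over the interior of $I_j$, the negative eigenspaces of $A_s$ form a vector bundle. We write $V_j$ for its restriction to a copy of $J$.

### 6.1. A single wall

Fix a wall $\lambda=\lambda_i$. Realize $V_i$ and $V_{i-1}$ as the negative bundles of $A_{\lambda+\varepsilon}$ and $A_{\lambda-\varepsilon}$, for a small $\varepsilon<1/4$. Let $\partial_i\colon V_i\to V_{i-1}$ be the orthogonal projection.

**Lemma 6.1.1.** *The form $Q_\lambda$ is non-positive on $V_i$, with null space $H^0(E_i)$, and non-negative on $V_i^\perp$. The same holds for $V_{i-1}$, with null space $H^1(E_i)$. There is a smooth fiberwise quasi-isomorphism from $\partial_i$ to the Dolbeault complex of $E_i$, and $\ker\partial_i=H^0(E_i)$.*

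**Proof.** Let $\mathcal M\subset F_h$ be the subspace on which $T=\lambda$ and $D_h^2\le\lambda^2+1$. It is invariant under every $A_s$. On $\mathcal M^\perp$ the eigenvalues of $A_\lambda$ have absolute value at least $1$, by Equations 2 and 9. There, each $Q_s$ with $|s-\lambda|\le\varepsilon$ is negative definite on both negative spaces, and positive definite on their orthogonal complements. In particular, $\partial_i$ is an isomorphism on this summand.

The space $\mathcal M$ is the orthogonal sum of $H^0(E_i)$, $H^1(E_i)$ and planes. Each plane has an orthonormal basis $\alpha_0,\beta_0$ with $P\alpha_0=x\beta_0$ and $P^*\beta_0=x\alpha_0$, where $x>0$. The operator $A_{\lambda\pm\varepsilon}$ acts on these three kinds of summand by
$$\mp\varepsilon,\qquad\pm\varepsilon,\qquad\begin{pmatrix}\mp\varepsilon&x\\x&\pm\varepsilon\end{pmatrix}.$$
Take $0<\vartheta<\pi/4$ with $\tan2\vartheta=x/\varepsilon$. The negative eigenvectors in the plane are
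$$v_+=\cos\vartheta\,\alpha_0-\sin\vartheta\,\beta_0,\qquad v_-=-\sin\vartheta\,\alpha_0+\cos\vartheta\,\beta_0 .$$
The form $Q_\lambda$ is negative on $v_\pm$ and positive on their orthogonal complements. This proves the claims about $Q_\lambda$. Also $\partial_iv_+=-x(\varepsilon^2+x^2)^{-1/2}v_-$, so $\partial_i$ has kernel $H^0(E_i)$ and cokernel $H^1(E_i)$.

Let $v_\alpha,v_\beta$ be the two components of the projection of $v$ to the $\lambda$-eigenspace of $T$. Let $\chi$ be a smooth function supported in $(-1,1)$, with $\chi(0)=1$. The formulas above show that
$$v\mapsto\chi(P^*P)v_\alpha\ \text{ on }V_i,\qquad v\mapsto-\chi(PP^*)(\varepsilon^2+PP^*)^{1/2}v_\beta\ \text{ on }V_{i-1}\tag{10}$$
define a chain map from $\partial_i$ to $P$. It is an isomorphism on kernels and cokernels. □

**Proof of Theorem 2.** The part of $\Omega$ over $I_j$ is a manifold with boundary. It is equivalent to its interior, and hence to $V_j-0$. The boundary fibers are collared, so $\Omega$ is the homotopy colimit of these pieces and the spaces $\Omega_{\lambda_i}$.

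Let $v+v'\in\Omega_{\lambda_i}$, with $v\in V_i$ and $v'\in V_i^\perp$. Since $H^0(E_i)\subset\ker A_{\lambda_i}$ and $Q_{\lambda_i}(v')\ge0$, we have $v\notin H^0(E_i)$. The function $t\mapsto Q_{\lambda_i}(v+tv')$ is convex, and negative at $t=0$ and $t=1$. So projection gives a deformation retraction
$$(F,\Omega_{\lambda_i})\simeq(V_i,V_i-\ker\partial_i).\tag{11}$$

As $Q_s$ is affine in $s$, the subspace $V_i-\ker\partial_i$ can be moved inside $\Omega$ from $s=\lambda_i$ to $s=\lambda_i+\varepsilon$. So the map to the piece over $I_i$ is induced by the identity of $V_i$. By the same argument, the map to the piece over $I_{i-1}$ is induced by projection to $V_{i-1}$, which is $\partial_i$. □

### 6.2. Genus zero

**Proof of Theorem 3.** Take $F=\mathcal E^{[-\mu,\mu]}$, which is invariant under every $D_{s\eta}$. On the invariant subspace $U\subset F$ we have
$$Q_s=\sum_i(\lambda_i-s)(\|\alpha_i\|^2-\|\beta_i\|^2),\qquad\alpha_i\in H^0(E_i),\ \beta_i\in H^1(E_i).\tag{12}$$
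On $F\cap U^\perp$, the operator is invertible for all $s\in I$. Its negative bundle is equivariantly isomorphic to $I\times V'$, where $V'$ is the negative space at $s=0$.

For small $\varepsilon>0$, let $\mathcal U\subset U\times I$ be the invariant set on which $\alpha_i=0$ unless $s\ge\lambda_i+\varepsilon$, and $\beta_i=0$ unless $s\le\lambda_i-\varepsilon$. Its fiber over the midpoint of $I_j$ is $U_j$, and its fiber over $\lambda_i$ is $U_{i-1}\cap U_i$. By Equation 12 there are equivariant maps
$$\Omega\longleftarrow(\mathcal U\times V')-0\longrightarrow(Z\times V')-0,$$
given by inclusion and by forgetting $s$.

The first map is an equivalence over each wall, where it is the inclusion of the punctured negative space. It is also an equivalence over each $I_j$, where both sides are equivalent to $(U_j\oplus V')-0$. These equivalences are equivariant for the stabilizers of the pieces, and the wall fibers are collared. By the gluing lemma, the first map is a $G$-equivalence.

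For the second map, note that $U_i\cap U_l\subset U_j$ when $i\le j\le l$. So $Z$ is built, starting from the middle of $I$ and working outwards, by attaching each $U_j$ along its intersection with the preceding space. The gluing lemma applies again.

Since $Z$ is a cone, $X\simeq Z^+\wedge S^{V'}$. The non-positive space of $\widehat D_0=D_0-\xi/2$ on $F$ is $V'\oplus U_\flat$, where
$$U_\flat=U^{<0}\oplus\mathcal E^{[0,\xi/2]},\qquad U^{<0}=\bigoplus_{\lambda_i<0}H^0(E_i)\oplus\bigoplus_{\lambda_i>0}H^1(E_i).\tag{13}$$
This proves the first statement.

Replacing $g_\Sigma$ by $t^2g_\Sigma$ leaves $T$ unchanged, divides $P$ by $t$, and divides $\xi$ by $t^2$. For large $t$, Equation 2 gives $\mathcal E^{[0,\xi/2]}=\ker D_0$, and the second statement follows. □

**Proof of Corollary 1.0.1.** The fixed set of an equivariant index pair is an index pair for the flow on the fixed set. So the real type is a desuspension of $(Z^\iota)^+$.

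An antilinear symmetry acts on one-forms by minus the push-forward. If $\iota$ preserves $\eta$, it therefore reverses $I$ and interchanges $U_j$ with $U_{r-j}$. Since $U_j\cap U_{r-j}\subset U^{<0}\subset Z$, the set $Z^\iota$ is the vector space $(U^{<0})^\iota$. If $\iota$ reverses $\eta$, it fixes $I$ and is an antilinear involution of each $U_j$. □

**Remark 6.2.1.** Suppose that $Y$ is as in Theorem 3 and has infinite fundamental group. Its geometry is then $\mathrm{Nil}$ or $\widetilde{SL}_2$. By Meeks and Scott [18], any smooth action of a finite group preserves a geometric metric. After scaling, such a metric has the form $g_Y$, and its isometries preserve the orientation and the fibration. So Theorem 3 applies to every smooth finite group action preserving the $\mathrm{Spin}_c$ structure.

## 7. The Cohomology Formula

We compute the Borel cohomology of each term in Theorem 2 by restricting it to the zero section, whose Borel cohomology is $\Lambda$. Let $\mathbf e_j\in\Lambda$ be the equivariant Euler class of $V_j$. It is a unit in $\Lambda[u^{-1}]$, and restriction identifies $\widetilde H^*_{S^1}(\mathrm{Th}(V_j))$ with $\Lambda\mathbf e_j$.

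**Lemma 7.0.1.** *Restriction identifies $\widetilde H^*_{S^1}(X_i)$ with $\Lambda\mathbf e_{i-1}+\Lambda\mathbf e_i$.*

**Proof.** Regard $\partial_i$ as a section of the pull-back of $V_{i-1}$ to $V_i-0$. We claim that it is transverse to zero. By Equation 10, it suffices to show that for $0\ne\alpha\in H^0(E_i)$, the map $\mathcal H\to H^1(E_i)$ given by $v\mapsto[i\rho(v)\alpha]$ is onto. A class $\beta$ orthogonal to the image has $\Pi q^\perp(\alpha,\beta)=0$, so $\beta=0$ by Lemma 2.2.1.

Holomorphic sections of $E_i$ correspond to those of its de-singularization [19, Proposition 2.0.14]. So the zero set projectivizes to the submanifold
$$S=\mathrm{Sym}^{d_i}(|\Sigma|)\subset\mathbb P(V_i),$$
where $|\Sigma|$ is the underlying smooth curve. It is empty if $d_i<0$. By Macdonald [16], $H^*(S;\mathbb Z)$ is torsion-free, and is generated by $H^1(J)$ and the class of the divisors containing a given point. The latter is the restriction of $\pm u$. Thus $\Lambda\to H^*(S)$ is onto.

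Let $t_{i-1},t_i\in\widetilde H^*_{S^1}(X_i)$ be the pull-backs of the two Thom classes. The triple $(V_i,V_i-0,V_i-\ker\partial_i)$ gives an exact sequence
$$\Lambda t_i\to\widetilde H^*_{S^1}(X_i)\to H^{*-2\operatorname{rk}V_{i-1}}(S).$$
By transversality, $t_{i-1}$ maps to $1$. So $t_{i-1}$ and $t_i$ generate, and the image of restriction is as claimed.

Suppose that $xt_i+yt_{i-1}$ restricts to zero. Then $y\mathbf e_{i-1}=-x\mathbf e_i$ vanishes on $\mathbb P(V_i)$. On that manifold $\mathbf e_{i-1}$ is Poincaré dual to $S$, so $\int_Syz=0$ for all $z\in\Lambda$. By Poincaré duality on $S$, it follows that $y|_S=0$. Our class therefore lies in $\Lambda t_i$, on which restriction is injective. □

**Proof of Theorem 4.** By Lemma 6.1.1, $V_i-V_{i-1}$ is the index of the Dolbeault family of $E_i$, and hence of its de-singularization. Because the gauge transformations in $\Gamma$ are based, this family is the normalized Poincaré bundle of degree $d_i$ on $|\Sigma|$. Its index has rank $d_i+1-g$ and total Chern class $e^{-\theta}$ [2, Chapter VII]. Hence
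$$\mathbf e_i=u^{d_i+1-g}e^{-\theta/u}\,\mathbf e_{i-1},\qquad\Lambda\mathbf e_j=\mathbf e_0\Lambda_j .$$

The maps in Theorem 2 commute with restriction to the zero section, so they induce the inclusions of $\Lambda\mathbf e_{i-1}$ and $\Lambda\mathbf e_i$ into their sum. Dividing the Mayer-Vietoris sequence of the homotopy colimit by $\mathbf e_0$ gives the theorem. The shift of degrees is $\dim C_n^-+2\operatorname{rk}V_0$. □

## 8. Examples

### 8.1. Brieskorn spheres

Let $Y=\Sigma(a_1,a_2,a_3)$, and put
$$n_0=a_1a_2a_3-a_1a_2-a_2a_3-a_1a_3,$$
so that $K_\Sigma=N^{-n_0}$. Let $\mathcal S$ be the set of integers in $[0,n_0]$ which are non-negative integral combinations of $a_1a_2$, $a_2a_3$ and $a_1a_3$. For $0\le k\le n_0$, the space $H^0(N^{-k})$ is a line if $k\in\mathcal S$, and is zero otherwise. By Serre duality,
$$Z=\{(x,y)\in\mathbb C^{\mathcal S}\times\mathbb C^{\mathcal S}:\ x_ky_l=0\text{ whenever }k+l\le n_0\}.$$
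A lift of the Seifert circle acts with weight $k$ on $x_k$, and with weight $n_0-l$ on $y_l$.

For both $\Sigma(2,3,7)$ and $\Sigma(2,3,11)$, the variety $Z$ is a pair of lines, in agreement with [5]. The weights are $(0,1)$ in the first case and $(0,5)$ in the second. The subgroup of order five thus fixes one line in the first case, and all of $Z$ in the second.

### 8.2. Fibrations over $\mathbb{RP}^2$

Here $\mathcal K=0$, so $D_0$ is invertible by Lemma 2.2.1. Theorem 1 shows that the Floer homotopy type is a virtual representation sphere for the full symmetry group. For $G=S^1$ this recovers [4, Theorem 1.1].

### 8.3. Torsion

**Proof of Corollary 1.0.2.** Let $\Sigma$ be a torus with six cone points $x_1,\dots,x_6$ of order $m$, and let $x_0$ be a regular point. Put
$$N=\mathcal O(x_5+x_6-x_1-x_2-x_3-x_4),\qquad E^{(k)}=\mathcal O(x_0+(m-2)x_6)\otimes N^{-k},$$
where each cone point has degree $1/m$. Then $\deg N=-2/m$, and the circle bundle $Y$ of $N$ is a smooth manifold with $b_1=2$. Take $E=\pi^*E^{(0)}$.

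The de-singularization of $E^{(k)}$ has degree
$$d(k)=1+4\lfloor k/m\rfloor+\lfloor-k/m\rfloor+\lfloor(m-2-k)/m\rfloor .$$
For $k=0,\dots,m-1$ these degrees are $1,0,\dots,0,-1$, and these $m$ bundles occur among the $E_i$. Since $d(k+m)=d(k)+2$, the sequence $d_1,\dots,d_r$ consists of positive terms, then the block $-1,0,\dots,0,1$ of length $m$, and then negative terms.

Put $L_j=e^{-j\theta/u}\Lambda$. As $\theta^2=0$, we have $uL_j\subset L_{j'}$ for all $j,j'$. So at each wall outside the block, $\Lambda_{i-1}+\Lambda_i$ equals the summand farther from the block. These terms cancel successively from the two ends of $\delta$. After multiplication by a unit, the modules that remain are
$$L_0,\ u^{-1}L_1,\ \dots,\ u^{-1}L_{m-1},\ L_m .$$

In degree zero, each middle module, and so each sum of neighbors, is all of $\mathbb Z\oplus\mathbb Z\,\theta/u$. The two end modules are spanned by $1$ and by $1-m\theta/u$. The cokernel in this degree is therefore
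$$(\mathbb Z\oplus\mathbb Z\,\theta/u)\big/\langle1,\ 1-m\theta/u\rangle\cong\mathbb Z/m .$$
By Theorem 4, it injects into the Borel cohomology. □

**Remark 8.3.1.** The Heegaard Floer homology of Seifert fibered spaces with even $b_1$ is studied in [21, Section 10], by a mapping cone whose shape resembles that of $\delta$. We make no comparison here. An integral comparison would have to include the lower-order terms found by Jabuka and Mark [10], who discovered torsion in the Heegaard Floer homology of a surface times a circle.
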